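\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Vacuum boundary for the damped Euler equations]{Vacuum boundary and optimal convergence rate for\\ entropy solutions to the damped Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The large time behavior of the vacuum boundary is determined for bounded entropy solutions to the one-dimensional Euler equations with damping, for every adiabatic exponent $\gamma>1$ and compactly supported data of arbitrary size. Its distance to the free boundary of a Barenblatt solution tends to zero. We also identify the optimal rate at which the density converges in $L_1$.
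\end{abstract}

\maketitle

\section{Introduction and main results}\label{Sec1}

The one-dimensional flow of a polytropic gas through a porous medium is described by the Euler equations with frictional damping
\begin{subequations}\label{eq:problem}
\begin{equation}\label{eq:E}
\left\{
\begin{array}{rcl}
\p_t\rho+\p_x(\rho u)&=&0,\\[1ex]
\p_t(\rho u)+\p_x\big(\rho u^2+p(\rho)\big)&=&-\rho u,
\end{array}
\right.
\qquad (t,x)\in(0,\infty)\times\R,
\end{equation}
together with the initial conditions
\begin{equation}\label{eq:ic}
\rho(0)=\rho_0,\qquad (\rho u)(0)=\rho_0u_0.
\end{equation}
\end{subequations}
Here $\rho\ge0$ is the density, $u$ the velocity, and $p(\rho)=\kappa\rho^\gamma$, $\gamma>1$, the pressure. We set
\[
\theta:=\frac{\gamma-1}{2},\qquad \kappa:=\frac{\theta^2}{\gamma},\qquad \alpha:=\frac1{\gamma+1},
\]
the value of $\kappa$ being a normalization. The gas is initially surrounded by vacuum:
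\begin{equation}\label{data}
\rho_0,u_0\in L_\infty(\R),\qquad \rho_0\ge0,\qquad \supp\rho_0\subset[-R_0,R_0],\qquad M:=\|\rho_0\|_1>0.
\end{equation}

When inertia is neglected, \eqref{eq:E} reduces to the porous medium equation $\p_t\rho=\p_x^2p(\rho)$. Its Barenblatt solution of mass $M$ is
\[
\B(t,x):=\frac1{A(t)}B\Big(\frac{x}{A(t)}\Big),\qquad B(\xi):=B_0(1-\xi^2)_+^{1/(\gamma-1)},\qquad A(t):=\Big(\frac{\omega t}{\alpha}\Big)^{\alpha},
\]
where $B_0$ is fixed by $\|B\|_1=M$ and $\omega:=\theta B_0^{\gamma-1}$. V\'azquez \cite{Va83} proved by comparison arguments that the outer interfaces of any compactly supported solution to the porous medium equation are located at $\pm A(t)+o(1)$, up to a shift by the center of mass. Our aim is to show that the same is true for \eqref{eq:problem}, whose solutions develop shocks and obey no comparison principle.

The relation between the two models has a long history. Away from vacuum it goes back to Hsiao and Liu \cite{HL92}. For finite mass, Liu \cite{Li96} found explicit solutions which approach $\B$ and raised the question whether general solutions behave likewise. Two kinds of answers are available. For entropy solutions of arbitrary size, convergence of the density in Lebesgue spaces was shown by Huang, Marcati, and Pan \cite{HMP05}. Huang, Pan, and Wang \cite{HPW11} obtained convergence in $L_1$ with the rate $t^{-\alpha/4+\e}$ for $1<\gamma<3$, see \cite{GH19} for later improvements. Such estimates do not bound the support, since a small amount of gas could run far ahead. On the other hand, Luo and Zeng \cite{LZ16} determined the expansion rate of the vacuum boundary for small and smooth perturbations of the Barenblatt profile, see also \cite{Ze17} for spherically symmetric flows. For large data we know of no upper bound on the support better than the linear one which follows from the boundedness of $u$.

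In the absence of a comparison principle, supports can be studied by energy methods \cite{ADS02,Be96}. Lauren\c cot and Matioc \cite{LM17} showed that this approach gives the self-similar expansion rate even for a strongly coupled system, the thin film Muskat problem. They localize the energy of the whole system and close the resulting estimate by a weighted interpolation inequality. We follow this strategy, with two changes dictated by the hyperbolic nature of \eqref{eq:E}. First, our cut-off function depends on the displacement of a gas particle from its position in one of Liu's solutions. Second, the dissipation controls no derivative of $\rho$, and the role of the Gagliardo--Nirenberg inequality is taken over by an interaction estimate for pairs of entropies.

We work with the weak entropies of \cite{LPT94}. Let $\nu$ be the probability measure on $(-1,1)$ with density proportional to $(1-z^2)^\lambda$, where $\lambda:=(3-\gamma)/(2\gamma-2)>-1/2$. For $g\in C^2(\R)$ we put, with $v:=u+z\rho^\theta$,
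\[
\eta_g:=\rho\int g(v)\,d\nu(z),\qquad q_g:=\rho\int(u+\theta z\rho^\theta)g(v)\,d\nu(z),\qquad d_g:=\rho u\int g'(v)\,d\nu(z).
\]

\begin{defn}\label{Def1}
A pair $(\rho,u)\in L_\infty((0,\infty)\times\R;\R^2)$ is an entropy solution to \eqref{eq:problem} if
\begin{itemize}
\item[$(i)$] $\rho\ge0$, and $u=0$ where $\rho=0$,
\item[$(ii)$] $(\rho,\rho u):[0,\infty)\to L_\infty(\R;\R^2)$ is weakly-$*$ continuous and satisfies \eqref{eq:ic},
\end{itemize}
and if, for all convex $g\in C^2(\R)$,
\begin{equation}\label{ent}
\p_t\eta_g+\p_xq_g+d_g\le0\qquad\text{in the sense of distributions in $(0,\infty)\times\R$.}
\end{equation}
\end{defn}

The choices $g(v)=\pm1$ and $g(v)=\pm v$ give \eqref{eq:E}, while $g(v)=v^2/2$ gives the energy inequality
\begin{equation}\label{en}
\p_t\eta+\p_x\big(u(\eta+p(\rho))\big)\le-\rho u^2,\qquad \eta:=\frac{\rho u^2}{2}+\frac{p(\rho)}{\gamma-1}.
\end{equation}
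Entropy solutions are constructed by compensated compactness \cite{Di83,LPS96,LPT94}, see \cite{DCL89,HP06} for the damped system. Our results apply to every entropy solution, however obtained. We write
\[
s:=|u|+\rho^\theta,\qquad S_0:=\|s\|_\infty,\qquad \bar x:=\frac1M\int_\R(x+u_0)\rho_0\,dx,
\]
and denote the smallest and the largest point of $\supp\rho(t)$ by $x_-(t)$ and $x_+(t)$.

\begin{thm}[Vacuum boundary]\label{MT1}
Let $\gamma>1$, assume \eqref{data}, and let $(\rho,u)$ be an entropy solution to \eqref{eq:problem}. There are positive constants $\beta=\beta(\gamma)$ and $C=C(\gamma,M,R_0,S_0)$ such that
\[
\big|x_\pm(t)-\big(\bar x\pm A(t)\big)\big|\le Ct^{-\beta}\qquad\text{for all $t\ge2$.}
\]
Moreover, every subinterval of $[x_-(t),x_+(t)]$ on which $\rho(t)$ vanishes has length at most $Ct^{-\beta}$.
\end{thm}

The proof also yields the exact rate of convergence of the density. It shows that inertia leaves a trace in the form of a logarithmic shift in time.

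\begin{thm}[Optimal convergence rate]\label{MT2}
Under the assumptions of Theorem~\ref{MT1} there is $C=C(\gamma,M,R_0,S_0)$ such that
\begin{equation}\label{rate}
\big\|\rho(t)-\B\big(t+\gamma\alpha\ln t,\cdot-\bar x\big)\big\|_1\le\frac Ct\qquad\text{for all $t\ge2$,}
\end{equation}
and
\begin{equation}\label{darcy}
\int_\R\rho(t)\Big|u(t)-\frac{\alpha(x-\bar x)}{t}\Big|^2dx\le Ct^{2\alpha-3}\qquad\text{for a.e. $t\ge2$.}
\end{equation}
\end{thm}

\begin{rem}\label{R1}
\begin{itemize}
\item[$(a)$] For $0<\tau\le t$, the norm $\|\B(t+\tau)-\B(t)\|_1$ is comparable to $\tau/t$. Hence, for every solution, $\|\rho(t)-\B(t,\cdot-\bar x)\|_1$ is of exact order $t^{-1}\ln t$ as $t\to\infty$. Likewise, $\|\rho(t)-\B(t)\|_1$ is of exact order $t^{-\alpha}$ if $\bar x\ne0$.
\item[$(b)$] The rate in \eqref{rate} cannot be improved. Indeed, two time translates of the solution $\rho=B(x/a)/a$, $\rho u=\rho x\dot a/a$, with $a$ as in \eqref{ode} below, stay at a distance of order $1/t$ in $L_1(\R)$.
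\item[$(c)$] The exponent $\beta$, given in \eqref{beta}, is not expected to be optimal. We make no claim on the pointwise behavior of $\rho$ near $x_\pm(t)$.
\end{itemize}
\end{rem}

Both theorems are proved in Section~\ref{Sec2} with the help of two local estimates, which are established in Section~\ref{Sec3}. Several tools are borrowed from other works. Relative energies are used for the diffusive limit of \eqref{eq:E} in \cite{LT13}, and they are combined with the Wasserstein distance in \cite{CCT19}. Interfaces of the porous medium equation are controlled through particle displacements in \cite{CGT04}. The interaction identity in Section~\ref{S3b} is due to Varadhan, see \cite{GP13}. Local $L_\infty$-bounds for entropy solutions are derived by iteration in \cite{Si19} for scalar laws and in \cite{Go23} for isentropic flows with $\gamma=3$.

\section{Convergence of the vacuum boundary}\label{Sec2}

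From now on $(\rho,u)$ is a fixed entropy solution and $p=p(\rho)$. Constants denoted by $C$ depend only on $\gamma$, $M$, $R_0$, and $S_0$, and a time is called large if it exceeds such a constant. We write $O(t^{-\infty})$ for a quantity bounded by $C_nt^{-n}$ for every $n$. Estimates at a fixed time are understood to hold for almost every time, unless the quantity involved is continuous.

Since $|u|\le S_0$, the continuity equation gives $\|\rho(t)\|_1=M$ and
\begin{equation}\label{lin}
\supp\rho(t)\subset[-R_0-S_0t,R_0+S_0t],\qquad t\ge0.
\end{equation}
The center of mass $b(t):=M^{-1}\int_\R x\rho(t)\,dx$ solves $\ddot b+\dot b=0$, so that $|b-\bar x|+|\dot b|\le Ce^{-t}$. We shall compare $\rho$ with Liu's solution
\begin{equation}\label{ode}
\tilde\rho(t,x):=\frac1{a(t)}B\Big(\frac{x-b(t)}{a(t)}\Big),\qquad\text{where}\quad \ddot a+\dot a=\omega a^{-\gamma},\quad a(0)=1,\quad\dot a(0)=0.
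\end{equation}
Estimates of the following type go back to \cite{Li96}.

\begin{lemma}\label{L1}
The function $a$ is defined on $[0,\infty)$ and $0\le\dot a\le C$. For $t\ge2$, both $t^{-\alpha}a$ and $t^{1-\alpha}\dot a$ lie in $[1/C,C]$, and
\begin{equation}\label{asy}
\Big|\frac{\alpha}{\omega}a^{\gamma+1}-t-\gamma\alpha\ln t\Big|\le C,\qquad \Big|\dot a-\frac{\alpha a}{t}\Big|\le Ct^{\alpha-2}\ln t.
\end{equation}
\end{lemma}

\begin{proof}
The formula $\dot a(t)=\omega\int_0^te^{\tau-t}a^{-\gamma}(\tau)\,d\tau$ shows that $a$ is increasing and global, and that $\dot a\ge\omega(1-e^{-t})a^{-\gamma}$. Hence $a\ge(1+t)^\alpha/C$. Since $\gamma\alpha=1-\alpha$, the same formula gives $\dot a\le C(1+t)^{\alpha-1}$, and the two-sided bounds follow. Differentiating the equation once and twice, we obtain in the same way $|a''|\le C(1+t)^{\alpha-2}$ and $|a'''|\le C(1+t)^{\alpha-3}$. Consequently,
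\[
a^\gamma\dot a=\omega-a^\gamma a''=\omega+\gamma\omega\frac{\dot a}{a}+O\big((1+t)^{-2}\big).
\]
Integration yields the first estimate in \eqref{asy}. The second one then follows from $\dot a=\omega a^{-\gamma}-a''$.
\end{proof}

We next label the gas particles by their mass. The function $m(t,x):=\int_{-\infty}^x\rho(t,x')\,dx'$ is Lipschitz continuous, with $\p_xm=\rho$ and $\p_tm=-\rho u$. Define the continuous function $\xi=\xi(t,x)\in[-1,1]$ by
\[
\int_{-1}^{\xi(t,x)}B(r)\,dr=m(t,x).
\]
It is nondecreasing in $x$, and its truncations at the levels $\pm(1-\e)$ are Lipschitz continuous. Letting $\e\to0$ and using the boundedness of $u$, we find that $\xi\in W^1_{1,\rm loc}$, that $\xi(t,\cdot)$ is absolutely continuous, and that
\begin{equation}\label{xi}
B(\xi)\p_x\xi=\rho,\qquad \p_t\xi+u\p_x\xi=0\qquad\text{a.e.}
\end{equation}
In particular, $\xi(t,\cdot)$ maps the measure $\rho(t)\,dx$ to $B\,dr$. We set
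\[
\bar\rho:=\frac{B(\xi)}a,\qquad \bar p:=p(\bar\rho),\qquad \bar u:=\dot b+\dot a\xi,\qquad y:=a\p_x\xi\ge0,
\]
and introduce the displacement and the relative velocity
\[
Z:=x-b-a\xi,\qquad W:=u-\bar u.
\]
Then $|W|\le C$ and, since $(p(B))'(r)=-\omega rB(r)$,
\begin{equation}\label{id}
\rho=y\bar\rho,\qquad \p_xZ=1-y,\qquad \p_tZ+u\p_xZ=W,\qquad \p_x\bar p=-\omega a^{-\gamma}\rho\xi.
\end{equation}
Note also that $\int_\R\rho\xi\,dx=\int_\R\rho Z\,dx=0$. Finally, let
\[
h(y):=\frac{y^\gamma-\gamma y+\gamma-1}{\gamma-1},\qquad E:=\frac{\rho W^2}{2}+\bar p\,h(y),\qquad J:=(p-\bar p)(y-1)=\bar p(y^\gamma-1)(y-1).
\]
The functions $E$ and $J$ vanish outside $[x_-(t),x_+(t)]$, and $J\le C(1+y)$ is integrable in $x$. Moreover,
\begin{equation}\label{J}
\bar p(1-y)^2\le J,\qquad 0\le\bar p\,h(y)\le J.
\end{equation}
Indeed, $J-\bar p\,h(y)=\bar p\,y\,[(\gamma-1)y^\gamma-\gamma y^{\gamma-1}+1]/(\gamma-1)$ is non-negative by Young's inequality.

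The two local estimates on which the proofs rest read as follows.

\begin{prop}[Local energy estimate]\label{P1}
Let $\zeta\in C^1(\R)$ be positive, even, and nondecreasing on $[0,\infty)$, with $|\zeta'|\le k\zeta$ for some $k\ge0$. Define $F$ by $F''=\zeta$, $F(0)=F'(0)=0$, and set
\begin{align*}
\Phi_\zeta&:=\int_\R\big[\rho F(Z)+\rho F'(Z)W+4\zeta(Z)E\big]\,dx,\qquad
\D_\zeta:=\int_\R\zeta(Z)\big(3\rho W^2+J\big)\,dx.
\end{align*}
Then
\begin{equation}\label{equiv}
\frac12\int_\R\big[\rho F(Z)+4\zeta(Z)E\big]\,dx\le\Phi_\zeta\le\frac32\int_\R\big[\rho F(Z)+4\zeta(Z)E\big]\,dx
\end{equation}
and, in the sense of distributions in $(0,\infty)$,
\begin{equation}\label{LE}
\frac{d}{dt}\Phi_\zeta+\big(1-4k\|W(t)\|_\infty\big)\D_\zeta\le0,\qquad \frac d{dt}\int_\R E\,dx\le0.
\end{equation}
\end{prop}

\begin{prop}[Local bound on the speeds]\label{P2}
There are $L>0$ and $\e_0>0$, depending only on $\gamma$, with the following property. Let $n\ge1$ be an integer, $S>0$, and
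\[
\cR:=\{(t,x)\,:\,|t-t_0|<(n+1)L,\ |x-x_0|<2LS\}\subset(0,\infty)\times\R.
\]
If $s\le S$ a.e. in $\cR$ and $\iint_\cR\rho s^2\,dx\,dt\le\e_0(2^{-n}S)^{3+1/\theta}$, then $s\le2^{-n}S$ a.e. in a neighborhood of $(t_0,x_0)$.
\end{prop}

A first application of Proposition~\ref{P1} rules out large displacements. Take $\zeta(z)=\cosh(kz)$ with a constant $k>0$ such that $4k|W|\le1$. Then $\Phi_\zeta$ is nonincreasing, and it is bounded on $(0,1)$ by \eqref{lin}. Thus $\int_\R\rho\cosh(kZ)\,dx\le C$ by \eqref{equiv}, and therefore
\begin{equation}\label{far}
\int_{\{|Z|>\sqrt a\}}\rho Z^2\,dx=O(t^{-\infty}).
\end{equation}

To extract decay from \eqref{LE} we need some weighted inequalities. At a given time, let $x_*$ be a point with $\xi(t,x_*)=0$.

\begin{lemma}\label{L2}
If $f$ is locally absolutely continuous and $f(x_*)=0$, then
\begin{equation}\label{H}
\int_\R\rho|f|\,dx\le C\int_\R B^\gamma(\xi)|f'|\,dx,\qquad \int_{\{|\xi|<1\}}\frac{\rho|f|}{1-\xi^2}\,dx\le C\int_\R B(\xi)|f'|\,dx.
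\end{equation}
If moreover $f'=0$ a.e. on $\{y=0\}$, then, with $\langle f\rangle:=M^{-1}\int_\R\rho f\,dx$,
\begin{equation}\label{Poi}
\int_\R\rho\big(f-\langle f\rangle\big)^2dx\le\frac{a^{\gamma+1}}{\omega}\int_{\{y>0\}}\frac{\bar p\,|f'|^2}{y}\,dx.
\end{equation}
\end{lemma}

\begin{proof}
For an even weight $w\ge0$, Fubini's theorem and \eqref{xi} give
\[
\int_\R\rho\,w(\xi)|f|\,dx\le\int_\R\Big(\int_{|\xi|}^1wB\,dr\Big)|f'|\,dx.
\]
The choices $w=1$ and $w(r)=1/(1-r^2)$ yield \eqref{H}. Next, the left-hand side of \eqref{Poi} equals $M^{-1}\iint_{x_1<x_2}\rho(x_1)\rho(x_2)(f(x_2)-f(x_1))^2\,dx_1\,dx_2$, and
\[
\big(f(x_2)-f(x_1)\big)^2\le a\big(\xi(x_2)-\xi(x_1)\big)\int_{(x_1,x_2)\cap\{y>0\}}\frac{|f'|^2}{y}\,dx
\]
by the Cauchy--Schwarz inequality. Since $\int_\R\rho\xi\,dx=0$, we infer from \eqref{id} that
\[
\frac1M\iint_{x_1<x<x_2}\rho(x_1)\rho(x_2)\big(\xi(x_2)-\xi(x_1)\big)\,dx_1\,dx_2=\int_x^\infty\rho\xi\,dx_2=\frac{a^\gamma}{\omega}\bar p(x),
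\]
and \eqref{Poi} follows.
\end{proof}

The regions close to vacuum have to be treated separately. For $\e\in(0,1/2]$ we therefore split
\begin{equation}\label{split}
Z=Z(x_*)+Z_1+Z_2,\qquad \p_xZ_1=(1-y){\bf 1}_{\{y\ge1-\e\}},\qquad \p_xZ_2=(1-y){\bf 1}_{\{y<1-\e\}},
\end{equation}
with $Z_1(x_*)=Z_2(x_*)=0$.

\begin{lemma}\label{L3}
For $t\ge2$ we have
\[
\int_\R\rho Z^2\,dx\le Ct^{2\alpha-2},\qquad \int_\R E\,dx\le Ct^{2\alpha-3}.
\]
\end{lemma}

\begin{proof}
It suffices to consider large $t$. We use \eqref{split} with $\e=a^{-1/4}$. For $y\ge1-\e$, the mean value theorem gives $(y^\gamma-1)(y-1)\ge\gamma(1-\e)^\gamma(1-y)^2/y$. Hence, by \eqref{Poi},
\[
\int_\R\rho\big(Z_1-\langle Z_1\rangle\big)^2dx\le\frac{a^{\gamma+1}}{\gamma\omega(1-\e)^\gamma}\int_\R J\,dx.
\]
Since $B^\gamma(\xi)=a^\gamma\bar p/\kappa$, it follows from \eqref{J} and \eqref{H} that $\int_\R\rho|Z_2|\,dx\le Ca^\gamma\e^{-1}\int_\R J\,dx$. In addition, $|Z_2|\le Ct$ on $\supp\rho(t)$ by \eqref{lin}. Using $\langle Z\rangle=0$ and \eqref{far}, we obtain
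\begin{align*}
\int_\R\rho Z^2\,dx&=\int_\R\rho Z\big(Z_1-\langle Z_1\rangle\big)\,dx+\int_\R\rho ZZ_2\,dx\\
&\le\frac12\int_\R\rho Z^2\,dx+\Big(\frac{a^{\gamma+1}}{2\gamma\omega(1-\e)^\gamma}+\frac{Ca^{\gamma+1/2}}{\e}\Big)\int_\R J\,dx+O(t^{-\infty}).
\end{align*}
In view of \eqref{asy} and $\gamma\alpha=1-\alpha$, this gives
\begin{equation}\label{gap}
\int_\R\rho Z^2\,dx\le\frac{t}{1-\alpha}\big(1+Ct^{-\alpha/4}\big)\int_\R J\,dx+O(t^{-\infty}).
\end{equation}

We now apply Proposition~\ref{P1} with $\zeta\equiv1$ and $k=0$. By \eqref{J} we have $\int_\R E\,dx\le\D_1$. Young's inequality and \eqref{gap} then lead to
\[
\Phi_1\le\frac{1+t^{-1/2}}{2}\int_\R\rho Z^2\,dx+Ct^{1/2}\D_1\le\frac{t}{2-2\alpha}\big(1+Ct^{-\alpha/4}\big)\D_1+O(t^{-\infty}),
\]
so that, by \eqref{LE},
\[
\frac{d}{dt}\Phi_1+\frac{2-2\alpha}{t}\big(1-Ct^{-\alpha/4}\big)\Phi_1\le Ct^{-4}.
\]
As $t^{-1-\alpha/4}$ is integrable at infinity, we get $\Phi_1\le Ct^{2\alpha-2}$, and the first claim follows from \eqref{equiv}. Both inequalities in \eqref{LE} finally give
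\[
\frac t2\int_\R E(t)\,dx\le\int_{t/2}^t\D_1\,d\tau\le Ct^{2\alpha-2}.\qedhere
\]
\end{proof}

The relative energy controls the displacement in the interior of the gas, as well as the distance between the densities.

\begin{lemma}\label{L4}
For $t\ge2$ we have
\[
\sup_{x\in\R}B^\gamma(\xi)|Z|\le Ct^{\alpha-1},\qquad \|\rho(t)-\tilde\rho(t)\|_1\le\frac Ct.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{L3} gives $\int_\R B^\gamma(\xi)h(y)\,dx\le Ca/t^2$. We use \eqref{split} with $\e=1/2$. Observe that $(1-y)^2/y\le Ch(y)$ for $y\ge1/2$, that $1\le Ch(y)$ for $y<1/2$, and that
\[
\int_{\{|\xi|<1\}}B^{2-\gamma}(\xi)\,y\,dx=a\int_{-1}^1B^{2-\gamma}\,dr\le Ca.
\]
Hence, using the Cauchy--Schwarz inequality for the first integral,
\begin{equation}\label{Z12}
\int_\R B(\xi)|\p_xZ_1|\,dx\le\frac{Ca}{t},\qquad \int_\R B^\gamma(\xi)|\p_xZ_2|\,dx\le\frac{Ca}{t^2}.
\end{equation}
By \eqref{H} and $\langle Z\rangle=0$, this implies
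\begin{equation}\label{Z12b}
\int_{\{|\xi|<1\}}\frac{\rho|Z_1|}{1-\xi^2}\,dx\le\frac{Ca}t,\qquad \int_\R\rho|Z_2|\,dx\le\frac{Ca}{t^2},\qquad |Z(x_*)|\le\frac{Ca}t.
\end{equation}
Between $x_*$ and $x$, the function $B(\xi)$ is not smaller than its value at $x$. The first claim thus follows from \eqref{Z12} and the bound on $Z(x_*)$.

On $\{|\xi|<1\}$ we have $\tilde\rho/\bar\rho=B(\xi+Z/a)/B(\xi)$, whence
\[
(\rho-\tilde\rho)_+\le\bar\rho(y-1)_++\rho\Big(1-\frac{\tilde\rho}{\bar\rho}\Big)_+\le\frac{B(\xi)}{a}|\p_xZ_1|+C\rho\min\Big\{1,\frac{|Z|}{a(1-\xi^2)}\Big\}.
\]
The set $\{1-\xi^2<1/t\}$ carries a mass of at most $C/t$. Therefore
\[
\int_\R(\rho-\tilde\rho)_+\,dx\le\frac Ct+\frac Ca\int_{\{|\xi|<1\}}\rho\,\frac{|Z(x_*)|+|Z_1|}{1-\xi^2}\,dx+\frac{Ct}{a}\int_\R\rho|Z_2|\,dx\le\frac Ct
\]
by \eqref{Z12} and \eqref{Z12b}. Since $\rho$ and $\tilde\rho$ have the same mass, the second claim follows.
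\end{proof}

We now localize the energy to the set where $|Z|$ exceeds $t^{-\beta}$, with
\begin{equation}\label{beta}
\beta:=\frac{1-2\alpha}{4(3+1/\theta)}=\frac{(\gamma-1)^2}{4(\gamma+1)(3\gamma-1)}\in\Big(0,\frac1{12}\Big).
\end{equation}
By Lemma~\ref{L4} this set lies near the edge of the gas, where the weighted inequalities improve by a power of $t$.

\begin{lemma}\label{L5}
For $t\ge2$ we have
\begin{equation}\label{tail}
\|s(t)\|_\infty\le Ct^{-3\beta},\qquad \int_{\{|Z|>3t^{-\beta}\}}\rho\,dx=O(t^{-\infty}).
\end{equation}
\end{lemma}

\begin{proof}
Since $p\le(\gamma-1)\bar p\,h(y)+\gamma\kappa\rho\bar\rho^{\gamma-1}$, Lemmas~\ref{L1} and~\ref{L3} give
\[
\int_\R\rho s^2\,dx\le C\int_\R\big(E+\rho\bar u^2+\rho\bar\rho^{\gamma-1}\big)\,dx\le Ct^{2\alpha-1}.
\]
Given a large $t_0$ and $x_0\in\R$, we take $S=S_0$ and $n$ with $2^{-n}\le t_0^{-3\beta}<2^{1-n}$ in Proposition~\ref{P2}. Then $\iint_\cR\rho s^2\,dx\,dt\le Ct_0^{2\alpha-1}\ln t_0$, and the smallness condition holds because $3\beta(3+1/\theta)<1-2\alpha$. This proves the first estimate. In particular, $\|W(t)\|_\infty\le Ct^{-3\beta}$.

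Let $T$ be large and $t\in(T/2,T)$. We apply Proposition~\ref{P1} with
\[
\delta:=T^{-\beta},\qquad k:=T^{2\beta},\qquad \zeta(z):=\frac{\cosh(kz)}{\cosh(kz)+\cosh(2k\delta)}.
\]
Note that $\zeta\le1$, that $\zeta\le2e^{-k\delta}$ on $[-\delta,\delta]$, and that $\zeta\ge1/2$ outside $(-2\delta,2\delta)$. Since $4k\|W(t)\|_\infty\le1/2$, we infer from \eqref{equiv}, \eqref{LE}, and Lemma~\ref{L3} that
\begin{equation}\label{Phi}
\Phi_\zeta\le C,\qquad \frac d{dt}\Phi_\zeta+\frac12\D_\zeta\le0\qquad\text{in $(T/2,T)$.}
\end{equation}

To bound $\Phi_\zeta$ in terms of $\D_\zeta$ at a fixed time, we introduce
\[
G_0(z):=\int_0^{|z|}\sqrt{\zeta}\,dr,\qquad G(z):=\int_0^{|z|}\sqrt\zeta\,{\bf 1}_{[\delta,\sqrt a]}\,dr.
\]
The monotonicity of $\zeta$ gives $F'\le G_0G_0'$ on $[0,\infty)$, and so $F\le G_0^2/2$. Hence $F(z)\le G^2(z)+2e^{-k\delta}$ for $|z|\le\sqrt a$, while $F(z)\le z^2/2$ for all $z$. By \eqref{far},
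\begin{equation}\label{FG}
\int_\R\rho F(Z)\,dx\le\int_\R\rho\,G^2(Z)\,dx+O(T^{-\infty}).
\end{equation}
Where $|Z|\ge\delta$, Lemma~\ref{L4} yields $B^\gamma(\xi)\le CT^{\alpha-1+\beta}\le CT^{-1/4}$, and thus
\[
1-\xi^2\le CT^{-\sigma},\qquad \sigma:=\min\Big\{\frac{\gamma-1}{4\gamma},\frac\alpha2\Big\}.
\]
In particular $G(Z(x_*))=0$, and \eqref{H} gives
\[
\int_\R\rho\,G^2(Z)\,dx\le\int_{\{|Z|\ge\delta\}}\Lambda\,dx,\qquad \Lambda:=CB^\gamma(\xi)\,G(Z)\sqrt{\zeta(Z)}\,|1-y|.
\]
If $y\ge1/2$, then $B^{2\gamma}(\xi)\le Ca^{\gamma+1}(1-\xi^2)\rho\bar p$. By \eqref{J} and Young's inequality,
\[
\Lambda\le\frac12\rho\,G^2(Z)+CT^{1-\sigma}\zeta(Z)J\qquad\text{on $\{|Z|\ge\delta,\ y\ge1/2\}$.}
\]
If $y<1/2$, then $B^\gamma(\xi)|1-y|\le Ca^\gamma J$. Since $G\le\sqrt{a\zeta}$, we get in this case
\[
\Lambda\le Ca^{\gamma+1/2}\zeta(Z)J\le CT^{1-\sigma}\zeta(Z)J.
\]
Consequently, $\int_\R\rho\,G^2(Z)\,dx\le CT^{1-\sigma}\D_\zeta$. Together with \eqref{J}, \eqref{equiv}, and \eqref{FG}, this shows that
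\[
\Phi_\zeta\le CT^{1-\sigma}\D_\zeta+O(T^{-\infty}).
\]
Inserting this in \eqref{Phi} and integrating, we arrive at
\[
\int_\R\rho F(Z)\,dx\le2\Phi_\zeta\le Ce^{-T^\sigma/C}+O(T^{-\infty})\qquad\text{for a.e. $t\in(3T/4,T)$.}
\]
The left-hand side is continuous in $t$, so the bound also holds at $t=T$. As $F(z)\ge\delta^2/4$ for $|z|\ge3\delta$, the second estimate in \eqref{tail} follows.
\end{proof}

\bigskip
It remains to show that the region which carries almost no mass is in fact empty.

\begin{proof}[Proof of Theorem~\ref{MT1}]
By \eqref{lin} we need only consider large times. Set
\[
r(t):=\bar x+a(t)+5t^{-\beta}.
\]
Let $t_0$ be large and $x_0>r(t_0)$. In Proposition~\ref{P2} we choose $n$ with $2^{-n}\le t_0^{-2}<2^{1-n}$, and $S=Ct_0^{-3\beta}\le1/2$ such that $s\le S$ for $t>t_0/2$, which is possible by \eqref{tail}. The rectangle $\cR$ has width $4LS$, and $a$ varies by at most $Ct_0^{\alpha-1}\ln t_0$ in it. Both quantities are small compared with $t_0^{-\beta}$, so that
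\[
Z\ge x-b-a>3t^{-\beta}\qquad\text{in $\cR$.}
\]
Hence $\iint_\cR\rho s^2\,dx\,dt=O(t_0^{-\infty})$ by \eqref{tail}, and Proposition~\ref{P2} applies. We conclude that, for some large $T_0$,
\begin{equation}\label{slow}
|u|\le t^{-2}\qquad\text{a.e. in $\{t>T_0,\ x>r(t)\}$.}
\end{equation}

By Lemma~\ref{L1} we may assume that $r(t)+1/t$ is increasing on $[T_0,\infty)$. Given $T>T_0$, it then follows from \eqref{slow} that
\[
\p_t\big[m(t,x-1/t)\big]=\big[\rho(t^{-2}-u)\big](t,x-1/t)\ge0\qquad\text{a.e. in $(T_0,T)\times(r(T)+1/T,\infty)$.}
\]
Therefore $m(T,r(T))\ge m(T_0,r(T)-1/T_0)$. The right-hand side equals $M$ for large $T$, owing to \eqref{lin}. We have thus shown that
\begin{equation}\label{upper}
x_+(t)\le r(t)\le b(t)+a(t)+6t^{-\beta}\qquad\text{for large $t$.}
\end{equation}

Now let $t$ be large, $\delta:=t^{-\beta}$, and $x\in[x_-(t),x_+(t)]$. If $\xi(x)\ge1-\delta/a$, then $Z(x)\le7\delta$ by \eqref{upper}. Otherwise, the set of points $x'$ with $\xi(x)<\xi(x')<\xi(x)+\delta/a$ lies to the right of $x$ and carries a mass of at least $(\delta/a)^{\gamma/(\gamma-1)}/C$. By \eqref{tail} it contains a point with $Z(x')\le3\delta$, and then $Z(x)\le Z(x')+\delta\le4\delta$. The reflection $(x,u)\mapsto(-x,-u)$ gives the corresponding lower bound, so that $|Z|\le7\delta$ on $[x_-(t),x_+(t)]$. Since $|a-A|\le Ct^{\alpha-1}\ln t$ by \eqref{asy}, we end up with
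\[
\big|x-\bar x-A(t)\xi(t,x)\big|\le Ct^{-\beta}\qquad\text{for all $x\in[x_-(t),x_+(t)]$.}
\]
Both assertions follow, because $\xi(t,x_\pm(t))=\pm1$ and $\xi(t,\cdot)$ is constant on every interval where $\rho(t)$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT2}]
By \eqref{asy} we have $|a(t)/A(t+\gamma\alpha\ln t)-1|\le C/t$. Since $B\in W^1_1(\R)$ has compact support and $|b-\bar x|\le Ce^{-t}$, the estimate \eqref{rate} holds with $\tilde\rho$ in place of $\rho$. Lemma~\ref{L4} then gives \eqref{rate} for a.e. $t\ge2$, and weak lower semicontinuity extends it to all $t\ge2$. The estimate \eqref{darcy} follows from Lemmas~\ref{L1} and~\ref{L3} and the identity
\[
u-\frac{\alpha(x-\bar x)}t=W+\dot b+\Big(\dot a-\frac{\alpha a}{t}\Big)\xi-\frac\alpha t(Z+b-\bar x).\qedhere
\]
\end{proof}

\section{Local estimates for entropy solutions}\label{Sec3}

In this section we prove Propositions~\ref{P1} and~\ref{P2}. The operators $\dv$ and $\nabla$ act on the variables $(t,x)$.

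\subsection{The local energy estimate}\label{S3a}

We shall use the following product rule, which is obtained by mollifying $\psi$. If $\bU$ and $f$ are locally bounded, $\dv\bU=f$, and $\psi\in W^1_{1,\rm loc}$, then
\[
\dv(\psi\bU)=\psi f+\bU\cdot\nabla\psi.
\]
The corresponding inequality holds if $\dv\bU\le f$ and $\psi\ge0$. The rule applies to every $C^1$-function of $(t,x,\xi)$.

\begin{proof}[Proof of Proposition~\ref{P1}]
The monotonicity of $\zeta$ implies $|F'(z)|^2=2\int_0^zF'\zeta\,dr\le2F(z)\zeta(z)$. Hence
\[
\rho|F'(Z)W|\le\frac12\rho F(Z)+\zeta(Z)\rho W^2\le\frac12\big[\rho F(Z)+4\zeta(Z)E\big],
\]
which proves \eqref{equiv}.

Let $D:=\p_t+u\p_x$ and $\bar w:=\omega a^{1-\gamma}(1-\xi^2)/2$, so that $\rho\bar w=\gamma\bar py/(\gamma-1)$. The functions $\bar u$, $\bar w$, and $\bar p$ are $C^1$-functions of $(t,\xi)$. From \eqref{ode}, \eqref{xi}, and \eqref{id} we get
\begin{equation}\label{D}
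\rho D\bar u=-\rho\bar u-\p_x\bar p,\qquad \rho D\bar w=-\gamma\frac{\dot a}a\bar py,\qquad D\bar p=-\gamma\frac{\dot a}{a}\bar p,\qquad \p_x\bar u=\frac{\dot a}ay.
\end{equation}
The first identity and \eqref{eq:E} give
\[
\p_t(\rho W)+\p_x(\rho uW+p-\bar p)=-\rho W.
\]
We multiply this equation by $F'(Z)$ and the continuity equation by $F(Z)$. Since $DZ=W$ and $(p-\bar p)\p_xZ=-J$, we find
\begin{equation}\label{vir}
\frac d{dt}\int_\R\rho\big[F(Z)+F'(Z)W\big]\,dx=\int_\R\zeta(Z)\big(\rho W^2-J\big)\,dx.
\end{equation}

Next, with $\eta$ as in \eqref{en} and $Q:=uE+(p-\bar p)W$, we can write
\begin{align*}
E&=\eta-\rho u\bar u+\rho\Big(\frac{\bar u^2}2-\bar w\Big)+\bar p,\\
Q&=u(\eta+p)-(\rho u^2+p)\bar u+\rho u\Big(\frac{\bar u^2}2-\bar w\Big)+\bar p\bar u.
\end{align*}
It follows from \eqref{eq:E}, \eqref{en}, and \eqref{D} that
\begin{align*}
\p_tE+\p_xQ&\le-\rho uW-\rho WD\bar u-(p-\bar p)\p_x\bar u-\rho D\bar w+D\bar p-W\p_x\bar p\\
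&=-\rho W^2-\frac{\dot a}a\bar p\big[y^{\gamma+1}-(\gamma+1)y+\gamma\big]\le-\rho W^2.
\end{align*}
This gives the second inequality in \eqref{LE}. Multiplying by $\zeta(Z)$, we also obtain
\begin{equation}\label{loc}
\frac d{dt}\int_\R\zeta(Z)E\,dx\le-\int_\R\zeta(Z)\rho W^2\,dx+\int_\R\zeta'(Z)W(E-J)\,dx.
\end{equation}
By \eqref{J} we have $|E-J|\le\rho W^2/2+J$, so the last integral does not exceed $k\|W(t)\|_\infty\D_\zeta$. Adding four times \eqref{loc} to \eqref{vir} completes the proof.
\end{proof}

\subsection{An interaction estimate}\label{S3b}

The superlinear gain needed for Proposition~\ref{P2} comes from the next lemma, in which $\|\cdot\|$ is the total variation of a measure on $\R^2$.

\begin{lemma}\label{L6}
Let $\bU=(U_0,U_1)$ and $\bV=(V_0,V_1)$ be bounded and compactly supported vector fields on $\R^2$ whose divergences are finite measures. If $|V_0|\le U_0$, then
\[
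\iint(U_0V_1-U_1V_0)\,dx\,dt\le\|\dv\bU\|\big(\|\dv\bU\|+\|\dv\bV\|\big).
\]
\end{lemma}

\begin{proof}
After mollification we may assume that both fields are smooth. Then $\|V_0(t)\|_1\le\int_\R U_0(t)\,dx\le\|\dv\bU\|$ for all $t$. It remains to integrate in time the identity
\begin{align*}
\frac d{dt}\iint_{x<x'}U_0(x)V_0(x')\,dx\,dx'&=\int_\R(U_0V_1-U_1V_0)\,dx\\
&\quad+\iint_{x<x'}\big[\dv\bU(x)V_0(x')+U_0(x)\dv\bV(x')\big]\,dx\,dx'.\qedhere
\end{align*}
\end{proof}

We apply it to the entropies generated by $g(v)=v^N$, for which we write $\eta_N$, $q_N$, and $d_N$. Let $c:=\rho^\theta$ and $K:=7+2\max\{\lambda,0\}$. In the rest of the paper the constants $C$ depend only on $\gamma$.

\begin{lemma}\label{L7}
For every even $N\ge2$,
\[
d_N\ge\frac N2\eta_N{\bf 1}_{\{|u|\ge c\}},\qquad \rho^2c^2s^{2N}\le CN^{K-3}\big(\eta_Nq_{N+1}-q_N\eta_{N+1}\big).
\]
\end{lemma}

\begin{proof}
By symmetry we may assume $u\ge0$. Since $\nu$ is even and $v\mapsto v^{N-1}$ is odd and increasing, we have $d_N\ge0$. If $u\ge c$, then $0\le v\le2u$, and so $uv^{N-1}\ge v^N/2$. This proves the first inequality. With $v'=u+z'c$, symmetrization in $(z,z')$ gives
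\[
\eta_Nq_{N+1}-q_N\eta_{N+1}=\frac\theta2\rho^2c^2\iint(z-z')^2v^N(v')^N\,d\nu(z)\,d\nu(z').
\]
We keep only $z\in[1-1/(3N),1]$ and $z'\in[1-1/N,1-2/(3N)]$. There $|z-z'|\ge1/(3N)$, and both $v^N$ and $(v')^N$ are at least $(1-1/N)^Ns^N\ge s^N/4$. Each of the two intervals has $\nu$-measure at least $N^{-1-\max\{\lambda,0\}}/C$, whence the second inequality.
\end{proof}

\subsection{The limit $N\to\infty$}\label{S3c}

Set $L:=128(2+\theta)$. An iteration of Moser type shows that small energy improves any given bound on $s$.

\begin{lemma}\label{L8}
There is $\e_0=\e_0(\gamma)>0$ with the following property. If $s\le S$ a.e. in
\[
\cR':=\{|t-t_1|<L,\ |x-x_1|<LS\}\subset(0,\infty)\times\R
\]
and $\iint_{\cR'}\rho s^2\,dx\,dt\le\e_0S^{3+1/\theta}$, then $s\le S/2$ a.e. in a neighborhood of $(t_1,x_1)$.
\end{lemma}

\begin{proof}
The family of inequalities \eqref{ent} is invariant under the transformation
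\[
(\rho,u)\mapsto\big(S^{-1/\theta}\rho,S^{-1}u\big)(t_1+t,x_1+Sx).
\]
We may thus assume that $S=1$ and $\cR'=(-L,L)^2$. Let $N\ge2$ be even. In $\cR'$ we have $|v|\le1$, and therefore
\begin{equation}\label{bds}
|\eta_{N+1}|\le\eta_N\le\rho s^N\le1,\qquad |q_N|,|q_{N+1}|\le(1+\theta)\eta_N,\qquad |d_{N+1}|\le(N+1)\eta_N.
\end{equation}
Put $\mu_j:=-(\p_t\eta_j+\p_xq_j+d_j)$. By \eqref{ent}, $\mu_N$ is a non-negative measure. The functions $3v^N\pm v^{N+1}$ are convex on $[-1,1]$, and their restrictions to this interval have convex $C^2$-extensions to $\R$. Hence $\mu_{N+1}$ is a measure in $\cR'$ with $|\mu_{N+1}|\le3\mu_N$.

Choose $\phi\in C_0^\infty(\cR')$ with $0\le\phi\le1$, $\phi=1$ on $(-L/2,L/2)^2$, and $|\p_t\phi|+(1+\theta)|\p_x\phi|\le1/32$. We define
\[
X_N:=\iint\phi^N\eta_N\,dx\,dt,\qquad Y_N:=\iint_{\{|u|<c\}}\phi^N\eta_N\,dx\,dt.
\]
Testing the definition of $\mu_N$ with $\phi^N$ and using $\phi^{N-1}/8\le\phi^N+8^{-N}$, we obtain
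\begin{equation}\label{test}
\int\phi^N\,d\mu_N+\iint\phi^Nd_N\,dx\,dt\le\frac N{32}\iint\phi^{N-1}\eta_N\,dx\,dt\le\frac N4X_N+CN8^{-N}.
\end{equation}
By Lemma~\ref{L7} the left-hand side is at least $N(X_N-Y_N)/2$, so that
\begin{equation}\label{XY}
X_N\le2Y_N+C8^{-N}.
\end{equation}
Furthermore, \eqref{bds} and \eqref{test} show that $\bU:=\phi^N(\eta_N,q_N)$ and $\bV:=\phi^N(\eta_{N+1},q_{N+1})$ satisfy
\[
\|\dv\bU\|+\|\dv\bV\|\le CN\big(X_N+8^{-N}\big).
\]
Lemmas~\ref{L6} and~\ref{L7} then give
\begin{equation}\label{gain}
\iint\phi^{2N}\rho^2c^2s^{2N}\,dx\,dt\le CN^{K-1}\big(X_N+8^{-N}\big)^2.
\end{equation}
Fix an even integer $\ell\ge2+1/\theta$. Where $|u|<c$ we have $s\le2c$, and hence $s^\ell\le C\rho c^2$. Thus $Y_{2N+\ell}$ is bounded by a constant times the left-hand side of \eqref{gain}. Combining this with \eqref{XY} for the exponent $2N+\ell$, we arrive at
\[
X_{2N+\ell}\le CN^{K-1}\big(X_N+8^{-N}\big)^2.
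\]
Consequently, there is an even $N_0=N_0(\gamma)\ge2$ such that, for all even $N\ge N_0$,
\[
X_N\le4^{-N}N^{-K}\quad\Longrightarrow\quad X_{2N+\ell}\le CN^{-K-1}4^{-2N}\le4^{-(2N+\ell)}(2N+\ell)^{-K}.
\]
We set $\e_0:=4^{-N_0}N_0^{-K}$. Then $X_{N_0}\le\iint_{\cR'}\rho s^2\,dx\,dt\le\e_0$, and by induction
\[
\iint\rho\int(4\phi v)^N\,d\nu\,dx\,dt=4^NX_N\le1
\]
for a sequence of even exponents $N\to\infty$. Since $\nu$ has full support in $[-1,1]$, this implies $\phi s\le1/4$ a.e. on $\{\rho>0\}$. On $\{\rho=0\}$ we have $s=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P2}]
For $0\le j\le n$ let
\[
\cR_j:=\{|t-t_0|<(n+1-j)L,\ |x-x_0|<2^{1-j}LS\}.
\]
We claim that $s\le2^{-j}S$ a.e. in $\cR_j$. This holds for $j=0$ by assumption. If it holds for some $j<n$, then Lemma~\ref{L8}, with $2^{-j}S$ in place of $S$, applies at every point $(t_1,x_1)\in\cR_{j+1}$, because the corresponding rectangle $\cR'$ is contained in $\cR_j$. The claim for $j+1$ follows, and the case $j=n$ is the assertion.
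\end{proof}

\begin{thebibliography}{99}

\bibitem{ADS02} S.~N. Antontsev, J.~I. D\'iaz, and S.~Shmarev. \emph{Energy Methods for Free Boundary Problems}. Birkh\"auser, Boston, 2002.

\bibitem{Be96} F.~Bernis. Finite speed of propagation and continuity of the interface for thin viscous flows. \emph{Adv. Differential Equations}, 1:337--368, 1996.

\bibitem{CCT19} J.~A. Carrillo, Y.-P. Choi, and O.~Tse. Convergence to equilibrium in Wasserstein distance for damped Euler equations with interaction forces. \emph{Comm. Math. Phys.}, 365:329--361, 2019.

\bibitem{CGT04} J.~A. Carrillo, M.~P. Gualdani, and G.~Toscani. Finite speed of propagation in porous media by mass transportation methods. \emph{C. R. Math. Acad. Sci. Paris}, 338:815--818, 2004.

\bibitem{DCL89} X.~Ding, G.-Q. Chen, and P.~Luo. Convergence of the fractional step Lax--Friedrichs scheme and Godunov scheme for the isentropic system of gas dynamics. \emph{Comm. Math. Phys.}, 121:63--84, 1989.

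\bibitem{Di83} R.~J. DiPerna. Convergence of the viscosity method for isentropic gas dynamics. \emph{Comm. Math. Phys.}, 91:1--30, 1983.

\bibitem{GH19} S.~Geng and F.~Huang. $L^1$-convergence rates to the Barenblatt solution for the damped compressible Euler equations. \emph{J. Differential Equations}, 266:7890--7908, 2019.

\bibitem{Go23} W.~Golding. Unconditional regularity and trace results for the isentropic Euler equations with $\gamma=3$. \emph{SIAM J. Math. Anal.}, 55, 2023.

\bibitem{GP13} F.~Golse and B.~Perthame. Optimal regularizing effect for scalar conservation laws. \emph{Rev. Mat. Iberoam.}, 29:1477--1504, 2013.

\bibitem{HL92} L.~Hsiao and T.-P. Liu. Convergence to nonlinear diffusion waves for solutions of a system of hyperbolic conservation laws with damping. \emph{Comm. Math. Phys.}, 143:599--605, 1992.

\bibitem{HMP05} F.~Huang, P.~Marcati, and R.~Pan. Convergence to the Barenblatt solution for the compressible Euler equations with damping and vacuum. \emph{Arch. Ration. Mech. Anal.}, 176:1--24, 2005.

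\bibitem{HP06} F.~Huang and R.~Pan. Asymptotic behavior of the solutions to the damped compressible Euler equations with vacuum. \emph{J. Differential Equations}, 220:207--233, 2006.

\bibitem{HPW11} F.~Huang, R.~Pan, and Z.~Wang. $L^1$ convergence to the Barenblatt solution for compressible Euler equations with damping. \emph{Arch. Ration. Mech. Anal.}, 200:665--689, 2011.

\bibitem{LT13} C.~Lattanzio and A.~E. Tzavaras. Relative entropy in diffusive relaxation. \emph{SIAM J. Math. Anal.}, 45:1563--1584, 2013.

\bibitem{LM17} Ph.~Lauren\c cot and B.-V. Matioc. Finite speed of propagation and waiting time for a thin-film Muskat problem. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 147:813--830, 2017.

\bibitem{LPS96} P.-L. Lions, B.~Perthame, and P.~E. Souganidis. Existence and stability of entropy solutions for the hyperbolic systems of isentropic gas dynamics in Eulerian and Lagrangian coordinates. \emph{Comm. Pure Appl. Math.}, 49:599--638, 1996.

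\bibitem{LPT94} P.-L. Lions, B.~Perthame, and E.~Tadmor. Kinetic formulation of the isentropic gas dynamics and $p$-systems. \emph{Comm. Math. Phys.}, 163:415--431, 1994.

\bibitem{Li96} T.-P. Liu. Compressible flow with damping and vacuum. \emph{Japan J. Indust. Appl. Math.}, 13:25--32, 1996.

\bibitem{LZ16} T.~Luo and H.~Zeng. Global existence of smooth solutions and convergence to Barenblatt solutions for the physical vacuum free boundary problem of compressible Euler equations with damping. \emph{Comm. Pure Appl. Math.}, 69:1354--1396, 2016.

\bibitem{Si19} L.~Silvestre. Oscillation properties of scalar conservation laws. \emph{Comm. Pure Appl. Math.}, 72:1321--1348, 2019.

\bibitem{Va83} J.~L. V\'azquez. Asymptotic behaviour and propagation properties of the one-dimensional flow of gas in a porous medium. \emph{Trans. Amer. Math. Soc.}, 277:507--527, 1983.

\bibitem{Ze17} H.~Zeng. Global resolution of the physical vacuum singularity for three-dimensional isentropic inviscid flows with damping in spherically symmetric motions. \emph{Arch. Ration. Mech. Anal.}, 226:33--82, 2017.

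\end{thebibliography}

\end{document}
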